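\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\gt}{\mathfrak g_{tor}}
\newcommand{\F}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\hv}{h^\vee}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\st}[1]{\langle #1\rangle}

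\begin{document}

\begin{center}
{\bf\Large Evaluation Representations of Quantum Toroidal Algebras\\[1mm]
and Vogel's Parameters}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We construct evaluation representations of the affine Yangian, the quantum toroidal algebra and the elliptic quantum toroidal algebra associated with an arbitrary simple Lie algebra $\g$ of rank at least two. They have the size of one irreducible module of the affine algebra $\gh$ and one free boson. We show that the irreducible vacuum module of level $k\neq0$ extends in this way to the affine Yangian if and only if $-2k$ is one of the three Vogel parameters of $\g$. One of these levels is $1$. The other two are negative, and equal $-6$ and $-10$ for $E_8$. In particular the vertex algebras of the Deligne exceptional series at level $-\hv/6-1$, extended by one boson, carry an explicit irreducible action of the affine Yangian. We determine the characters of the corresponding level-$(0,k)$ representations of the quantum toroidal algebra. For simply laced $\g$ we also obtain level-$(k,0)$ representations, in which the toroidal $Z$-algebra acts on the same space as the affine one.
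\end{abstract}

\section{Introduction}

The quantum toroidal algebra $U_q(\gt)$ is obtained by writing Drinfeld's current relations for an affine Cartan matrix \cite{GKV}. Its rational counterpart is the affine Yangian $Y(\gh)$ \cite{Guay,GNW}. Konno and Oshima \cite{KO} added an elliptic member $U_{q,\kappa,p}(\gt)$ to this family. They showed that its representations of non-zero level are controlled by a $Z$-algebra in the sense of Lepowsky and Wilson \cite{LW}. They also constructed two families of examples: the level one vertex representations for simply laced $\g$, and the $q$-Fock representation for $\mathfrak{gl}_N$.

These two families reflect the state of the subject. In type $A$ one has a large supply of small and explicit representations \cite{Saito,FJMM,FM}. One source of them is the evaluation homomorphism, due to Miki \cite{Miki} for the toroidal algebra and to Guay \cite{Guay} for the Yangian; see also \cite{FJM,Kodera}. It extends a module of $\widehat{\mathfrak{sl}}_N$, at a level tied to the parameters, at the cost of one additional boson. In the other types no such homomorphism is known. The modules of this size which have been constructed there are the level one modules of simply laced algebras, in their vertex operator form \cite{Jing,FJW,GRW} and their geometric form \cite{Nakajima,Varagnolo}. There is also a bosonic realization of level $-1/2$ in type $C$ \cite{JWZ}. One is thus led to ask, for a general $\g$, at which levels an irreducible module of the affine algebra carries a toroidal symmetry.

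The aim of this paper is to answer this question. The answer is given by the parameters which Vogel \cite{Vogel} attached to a simple Lie algebra. We call $-1/2$ times these parameters the \emph{Vogel levels} $k_1,k_2,k_3$. One has $k_1=1$, and the other two are as follows.
\begin{equation}\label{table}
\begin{array}{c|cccccccc}
\g&\mathfrak{sl}_n&\mathfrak{so}_n&\mathfrak{sp}_{2n}&G_2&F_4&E_6&E_7&E_8\\ \hline
k_2&-1&-2&-1/2&-5/3&-5/2&-3&-4&-6\\
k_3&-n/2&2-n/2&-1-n/2&-4/3&-3&-4&-6&-10
\end{array}
\end{equation}
Let $L_k(\g)$ be the simple affine vertex algebra of level $k$, and let $\F$ be the Fock space of one boson. At a Vogel level we give an explicit action of $Y(\gh)$ on $M\otimes\F$ for every $L_k(\g)$-module $M$ (Theorem \ref{evaluation}). At any other non-zero level we show that $L_k(\g)$ admits no such extension, whatever graded multiplicity space is used in place of $\F$ (Theorem \ref{converse}). We then transfer both statements to $U_q(\gt)$, where they become a character formula and its converse (Theorem \ref{main}), and we deduce representations of the elliptic algebra. For simply laced $\g$ we extend the irreducible $U_q(\gh)$-module itself, tensored with $\F$, to the toroidal algebra (Theorem \ref{levelk}). At $k=1$ this is the situation of the vertex representation in \cite{KO}. To our knowledge the representations of negative level are new in types $B,D,E,F,G$, and the classification of the levels is new in all types.

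The negative Vogel levels are familiar in another context. They are the collapsing levels of the minimal $W$-algebras \cite{AKMPP}. They include the levels $-\hv/6-1$ of the Deligne exceptional series \cite{Deligne,AM}, at which $L_k(\g)$ is, for $D_4$ and $E_{6,7,8}$, the chiral algebra of a four dimensional superconformal theory of rank one \cite{BLLPRR}. Our result reveals an affine Yangian symmetry of these algebras.

The proof has two ingredients. We take the degree one generators of $Y(\gh)$ to be bilinear in the currents, as in the Yangian symmetry of $SU(N)$ conformal field theories \cite{HHTBP,Schoutens}. By the presentation of Guay, Nakajima and Wendlandt \cite{GNW} only one relation is then in doubt. We first show that its defect is exactly the zero mode of a vector of degree three in the vacuum module. We then show that this vector is null precisely when $2k$ is a root of Vogel's cubic polynomial. The passage from the Yangian to the toroidal algebra follows an idea of Gautam and Toledano Laredo \cite{GTL}. Our modules are not integrable, so we give a direct proof, using a residue formula of the kind found in Negu\c t's work \cite{Negut}.

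Three limitations should be stated. We work at $\kappa=1$, which is a restriction only in type $A$. The action is given by closed formulas for the Yangian, whereas for the toroidal algebra we prove existence and compute characters. Finally, we do not address the conjecture on elliptic cohomology made in \cite{KO}.

The paper is organized as follows. Sec.\ref{sec:def} recalls the algebras and states the character formula. Sec.\ref{sec:null} is devoted to the null vector. In Sec.\ref{sec:yangian} we construct the evaluation representations of the affine Yangian and classify their levels. Sec.\ref{sec:zerok} treats the level-$(0,k)$ representations of the toroidal algebras. Sec.\ref{sec:kzero} treats the level-$(k,0)$ representations and their $Z$-algebra structure. Appendix \ref{app:cubic} proves a commutator formula, and Appendix \ref{app:char} proves the comparison of characters.

\section{Toroidal Algebras and Vogel's Parameters}\label{sec:def}

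\subsection{Notation}

Let $\g$ be a complex simple Lie algebra of rank $r\geq2$, with Cartan subalgebra $\h$, highest root $\theta$ and dual Coxeter number $\hv$. We normalize the invariant form by $(\theta,\theta)=2$ and denote by $h_\al\in\h$ the element corresponding to $\al\in\h^*$. We choose root vectors $e_\al$ with $(e_\al,e_{-\al})=1$, such that an anti-involution $\tau$ fixing $\h$ exchanges $e_\al$ and $e_{-\al}$.

Let $\gh=\g[t,t^{-1}]\oplus\C K$ and $x(n)=x\otimes t^n$. We set $e_{\al+n\delta}=e_\al(n)$ and $I=\{0,1,\dots,r\}$. The Chevalley generators are $x_i^\pm=e_{\pm\al_i}$ and $h_i=[x_i^+,x_i^-]$ for $i\in I$. We write
\[
b_{ij}=(\al_i,\al_j),\qquad \delta=\sum_{i\in I}n_i\al_i,\qquad
\la_i=(\la,\al_i),\qquad \varphi(x)=\prod_{n>0}(1-x^n).
\]
A $\gh$-module is smooth if each vector is killed by $\g(n)$ for large $n$. The irreducible module of highest weight $\la$ is denoted by $L(\la)$.

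Let $V_k$ be the universal vacuum module of level $k$, with vacuum $\one$ and maximal proper graded submodule $\cI_k$. Then $L_k(\g)=V_k/\cI_k=L(k\Lambda_0)$. For $v\in V_k$ homogeneous, $o(v)$ denotes the degree zero mode of the field of $v$. It acts on every smooth module of level $k$, and it vanishes on $L_k(\g)$-modules if $v\in\cI_k$.

Let $\{I_\mu\}$ be an orthonormal basis of $\g$ and $\Omega=\sum_\mu\ad I_\mu\otimes\ad I_\mu$. The Casimir operator acts by $2\hv$ on $\g$ and by $4\hv+2\Omega$ on $\g\otimes\g$. We use the following form of Vogel's observation.

\begin{thm}[\cite{Vogel,LM}]\label{vogel}
On the traceless symmetric tensors in $\g\otimes\g$, the operator $\Omega$ is annihilated by
\[
\cP(X)=(X-2k_1)(X-2k_2)(X-2k_3),
\]
where $k_1=1$ and $k_2,k_3$ are given in \eqref{table}. One has $k_1+k_2+k_3=-\hv/2$.
\end{thm}

\subsection{Quantum and elliptic quantum toroidal algebras}

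Let $q=e^\hbar$ be not a root of unity. We set $q^x=e^{\hbar x}$, $q_i=q^{b_{ii}/2}$ and $[x]=(q^x-q^{-x})/(q-q^{-1})$.

\begin{dfn}[\cite{GKV}]
The algebra $U_q(\gt)$ is generated by $X^\pm_{i,n}$, $H_{i,m}$, $K_i^{\pm1}$ $(i\in I,\ n\in\Z,\ m\neq0)$ and central elements $q^{\pm c/2}$. Set
\[
X_i^\pm(z)=\sum_nX^\pm_{i,n}z^{-n},\qquad
\Phi_i^\pm(z)=K_i^{\pm1}\exp\Bigl(\pm(q-q^{-1})\sum_{m>0}H_{i,\pm m}z^{\mp m}\Bigr).
\]
The $K_i$ commute with each other and with the $H_{j,m}$. The remaining relations are
\begin{gather*}
K_iX_j^\pm(z)K_i^{-1}=q^{\pm b_{ij}}X_j^\pm(z),\qquad
[H_{i,m},H_{j,n}]=\delta_{m+n,0}\frac{[b_{ij}m][cm]}m,\\
[H_{i,m},X_j^\pm(z)]=\pm\frac{[b_{ij}m]}mq^{\mp c|m|/2}z^mX_j^\pm(z),\\
(z-q^{\pm b_{ij}}w)X_i^\pm(z)X_j^\pm(w)=(q^{\pm b_{ij}}z-w)X_j^\pm(w)X_i^\pm(z),\\
[X_i^+(z),X_j^-(w)]=\frac{\delta_{ij}}{q_i-q_i^{-1}}
\Bigl(\delta(q^cw/z)\Phi_i^+(q^{c/2}w)-\delta(q^cz/w)\Phi_i^-(q^{c/2}z)\Bigr),
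\end{gather*}
and the Drinfeld--Serre relations.
\end{dfn}

The element $K_\delta=\prod_iK_i^{n_i}$ is central. A module has \emph{level $(k,l)$} if $q^{c/2}$ acts by $q^{k/2}$ and $K_\delta$ acts by $q^l$. (In \cite{KO} the sign of $l$ is the opposite one.) The generator $X^\pm_{i,n}$ has weight $\pm\al_i$ and loop degree $n$. As in \cite{KO}, the generators with $i\neq0$ together with $q^{\pm c/2}$ generate the \emph{horizontal} subalgebra, and the $X^\pm_{i,0},K_i^{\pm1}$ $(i\in I)$ generate the \emph{vertical} subalgebra. Both are images of $U_q(\gh)$.

The currents of the elliptic algebra $U_{q,1,p}(\gt)$ are obtained by the dressing
\begin{equation}\label{dress}
X_i^+(z)\ \longmapsto\ u_i^+(z,p)X_i^+(z)e^{-Q_i},\qquad
X_i^-(z)\ \longmapsto\ X_i^-(z)u_i^-(z,p)
\end{equation}
of \cite[Sec.2.3]{KO}. Here $u_i^+$ and $u_i^-$ are exponentials in the $H_{i,-m}$ and the $H_{i,m}$ $(m>0)$ respectively, with denominators $1-p^{*m}$ and $1-p^m$, where $p^*=pq^{-2c}$. The elements $e^{Q_i}$ shift the dynamical parameters. It is shown there that \eqref{dress} identifies $U_{q,1,p}(\gt)$ with $U_q(\gt)$, extended by $p$ and by the dynamical parameters and their shifts.

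\subsection{Affine Yangians}

\begin{dfn}[\cite{GNW}]
The algebra $Y(\gh)$ is generated by $x^\pm_{i,n},h_{i,n}$ $(i\in I,\ n\geq0)$ with the relations
\begin{gather*}
[h_{i,m},h_{j,n}]=0,\qquad[h_{i,0},x^\pm_{j,n}]=\pm b_{ij}x^\pm_{j,n},\qquad
[x^+_{i,m},x^-_{j,n}]=\delta_{ij}h_{i,m+n},\\
[y_{m+1},x^\pm_{j,n}]-[y_m,x^\pm_{j,n+1}]=\pm\tfrac12b_{ij}\{y_m,x^\pm_{j,n}\}
\qquad(y_m=h_{i,m}\ \text{or}\ y_m=x^\pm_{i,m}),
\end{gather*}
and the Serre relations. Here $\{a,b\}=ab+ba$. We set $h_i(u)=1+\sum_nh_{i,n}u^{-n-1}$ and $\tilde h_{i,1}=h_{i,1}-\frac12h_{i,0}^2$.
\end{dfn}

The elements $x^\pm_{i,0}=x_i^\pm$ and $h_{i,0}=h_i$ define an action of $\gh$ on every $Y(\gh)$-module. The next result applies because $r\geq2$.

\begin{thm}[{\cite[Theorem 2.13]{GNW}}]\label{minimal}
The algebra $Y(\gh)$ is presented by the generators with $n=0,1$, the Chevalley--Serre relations of $\gh$, the relations of degree one
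\begin{equation}\label{degone}
\begin{gathered}
{}[h_i,\tilde h_{j,1}]=0,\qquad
[\tilde h_{i,1},x_j^\pm]=[h_i,x^\pm_{j,1}]=\pm b_{ij}x^\pm_{j,1},\qquad
[x^+_{i,1},x_j^-]=[x_i^+,x^-_{j,1}]=\delta_{ij}h_{i,1},\\
[x^\pm_{i,1},x_j^\pm]-[x_i^\pm,x^\pm_{j,1}]=\pm\tfrac12b_{ij}\{x_i^\pm,x_j^\pm\},
\end{gathered}
\end{equation}
and the relation of degree two
\begin{equation}\label{degtwo}
[\tilde h_{i,1},\tilde h_{j,1}]=0 .
\end{equation}
\end{thm}

\subsection{Highest weight modules}

Both $U_q(\gt)$ and $Y(\gh)$ have a triangular decomposition. For $U_q(\gt)$ see \cite{Hernandez}. For $Y(\gh)$ the usual proof reduces to the Yangians of the subdiagrams with two vertices, which are of finite type. Hence there are irreducible highest weight modules with prescribed eigenvalues of the Cartan currents.

\begin{dfn}
Let $\la$ be a weight of $\gh$ of level $k$. We denote by $\LL_Y(\la)$ and $\LL_q(\la)$ the irreducible modules of $Y(\gh)$ and of $U_q(\gt)$ generated by a vector of weight $\la$, which is killed by all $x^+_{i,n}$ and $X^+_{i,n}$ respectively, and on which
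\[
h_i(u)=\frac{u+\la_i/2}{u-\la_i/2},\qquad\qquad
\Phi_i^\pm(z)=\frac{q^{\la_i}z-1}{z-q^{\la_i}},\quad q^{c/2}=1 .
\]
The module $\LL_q(\la)$ has level $(0,k)$. We say that $q$ is \emph{generic for $\la$} if $q^x\neq1$ for every non-zero $x$ in the $\Q$-span of $1,\la_0,\dots,\la_r$.
\end{dfn}

For $\la=k\Lambda_0$ with rational $k$, genericity only means that $q$ is not a root of unity.

\begin{thm}\label{main}
\begin{enumerate}
\item[(i)] Let $k$ be a Vogel level, let $L(\la)$ be an $L_k(\g)$-module, and let $q$ be generic for $\la$. Then
\[
\ch\LL_q(\la)=\frac{\ch L(\la)}{\varphi(e^{-\delta})}.
\]
\item[(ii)] Let $k\neq0,-\hv$, and let $q$ be generic for $k\Lambda_0$. If $\ch\LL_q(k\Lambda_0)/\ch L(k\Lambda_0)$ is a power series in $e^{-\delta}$, then $k$ is a Vogel level.
\end{enumerate}
\end{thm}

The proof is completed in Sec.\ref{sec:zerok}.

\section{A Null Vector of Degree Three}\label{sec:null}

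Throughout this section $k\neq0$. For a tensor we write $\st{x_1\otimes\dots\otimes x_m}=x_1(-1)\cdots x_m(-1)\one$. For $a\in\g$ we denote by $\iota_a$ the contraction of the first factor with $a$. A symmetric tensor $w$ of order $m$ is identified with the polynomial $(w,\xi^{\otimes m})$ in $\xi\in\g$. Invariance of the form gives
\begin{equation}\label{omega}
\iota_a\Omega(x\otimes y)=-[[a,x],y].
\end{equation}

A vector of positive degree in $V_k$ lies in $\cI_k$ if and only if its images under all $a(1)$ do, because $\g(1)$ generates $t\g[t]$. Since $k\neq0$, the submodule $\cI_k$ has no vectors of degree one. Each vector of degree two is uniquely of the form $\st w+u(-2)\one$ with $w$ symmetric and $u\in\g$.

\begin{lem}\label{two}
One has
\[
a(1)\bigl(\st w+u(-2)\one\bigr)=\bigl(\iota_a(2k-\Omega)w+[a,u]\bigr)(-1)\one .
\]
In particular $\st w+u(-2)\one\in\cI_k$ if and only if $(2k-\Omega)w=0$ and $u=0$.
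\end{lem}
\begin{proof}
The formula follows from \eqref{omega} and
\[
a(1)\st{x\otimes y}=\bigl(k(a,x)y+k(a,y)x+[[a,x],y]\bigr)(-1)\one .
\]
The operator $a\mapsto\iota_a(2k-\Omega)w$ is symmetric and $a\mapsto[a,u]$ is skew. So their sum vanishes only if both do.
\end{proof}

For $x,y\in\g$ let $s_{x,y}$ be the symmetric tensor of order three with polynomial $(x,(\ad\xi)^3y)$. For $\nu\in\C$ define
\begin{equation}\label{null}
\begin{gathered}
S(x,y)=\st{s_{x,y}},\qquad D(x,y)=\bigl(x(-2)y(-1)-y(-2)x(-1)\bigr)\one,\\
N_\nu(x,y)=S(x,y)-6\nu D(x,y).
\end{gathered}
\end{equation}
These are $\g$-equivariant functions of $x\wedge y$. If $[x,y]=0$, then $\Omega(x\wedge y)=0$ by \eqref{omega} and the Jacobi identity. Therefore
\begin{equation}\label{casimir}
\text{for $[x,y]=0$, every equivariant image of $x\wedge y$ has Casimir eigenvalue $4\hv$.}
\end{equation}
Let $w_a$ be the symmetric tensor with polynomial $(\xi,[a,x])(\xi,y)-(\xi,[a,y])(\xi,x)$. Its trace is $2(a,[x,y])$. Set
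\[
Q_\nu(X)=X^2+(2k+\hv)X-8\nu .
\]

\begin{lem}\label{three}
If $[x,y]=0$, then $a(1)N_\nu(x,y)\equiv\frac34\st{Q_\nu(\Omega)w_a}$ modulo $\g(-2)\one$.
\end{lem}
\begin{proof}
Modulo $\g(-2)\one$, the vector $\st w$ depends only on the symmetrization of $w$. Thus $a(1)D(x,y)\equiv\st{w_a}$.

Put $s=s_{x,y}$. Moving $a(1)$ to the right in $\st s$ produces three central terms and three double brackets. By \eqref{omega} and the symmetry of $s$,
\[
a(1)\st s\equiv3k\st{\iota_as}-\tfrac32\st{\iota_a(\Omega_{12}+\Omega_{13})s}.
\]
By \eqref{casimir}, the operator $\Omega_{12}+\Omega_{13}+\Omega_{23}$ acts on $s$ by $\frac12(4\hv-6\hv)=-\hv$. Hence
\[
a(1)\st s\equiv\tfrac32\st{(2k+\hv+\Omega)\iota_as}.
\]
It remains to show that $\iota_as=\frac12\Omega w_a$.

Write $A=\ad a$ and $\Xi=\ad\xi$. The operator $\Omega$ sends the polynomial $(\xi,u)(\xi,v)$ to $-(u,\Xi^2v)$. It follows that
\[
\Omega w_a=\bigl(x,(A\Xi^2+\Xi^2A)y\bigr),\qquad
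3\,\iota_as=\bigl(x,(A\Xi^2+\Xi A\Xi+\Xi^2A)y\bigr).
\]
The operator $A\Xi^2-2\Xi A\Xi+\Xi^2A$ equals $\ad[[a,\xi],\xi]$. Its matrix element between $x$ and $y$ vanishes because $[x,y]=0$. So $3\iota_as=\frac32\Omega w_a$.
\end{proof}

\begin{prop}\label{nullprop}
\begin{enumerate}
\item[(i)] Let $k$ be a Vogel level and set
\begin{equation}\label{nu}
\nu_k=-\frac{k_1k_2k_3}{2k}.
\end{equation}
Then $N_{\nu_k}(x,y)\in\cI_k$ whenever $[x,y]=0$.
\item[(ii)] Let $\al$ be a root of $\g$. Suppose that for some $\nu$ one has $e_\al(1)N_\nu(h,h')\in\cI_k+\g(-2)\one$ for all $h,h'\in\h$. Then $k$ is a Vogel level.
\end{enumerate}
\end{prop}
\begin{proof}
(i) Put $N=N_{\nu_k}(x,y)$. Define $u,u'\in\End\g$ by
\[
a(1)N=\tfrac34\st{Q_{\nu_k}(\Omega)w_a}+u(a)(-2)\one,\qquad a(2)N=u'(a)(-1)\one .
\]
Since $k_1+k_2+k_3=-\hv/2$, we have $(X-2k)Q_{\nu_k}(X)=\cP(X)$. The tensor $w_a$ is traceless. By Theorem \ref{vogel} and Lemma \ref{two}, the first term of $a(1)N$ lies in $\cI_k$. So it suffices to prove $u=0$.

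We have $a'(1)a(1)N=[a',u(a)](-1)\one$. Hence the relation $[a(1),a'(1)]=[a,a'](2)$ gives
\[
u'([a,a'])=[u(a),a']+[a,u(a')].
\]
Put $a'=I_\mu$, take the bracket with $I_\mu$ and sum over $\mu$. Regarding $u$ also as the tensor $\hat u=\sum_\mu u(I_\mu)\otimes I_\mu$ and using \eqref{omega}, we find
\[
\sum_\mu(\ad I_\mu)\,u'\,(\ad I_\mu)(a)=2\hv u(a)-\iota_a\Omega\hat u .
\]
Both $u$ and $u'$ are equivariant images of $x\wedge y$, so their Casimir eigenvalue is $4\hv$. This means that $\Omega\hat u=0$ and $\sum_\mu(\ad I_\mu)u'(\ad I_\mu)=0$. Thus $u=0$.

(ii) Choose $h,h'$ linearly independent with $\al(h)\neq0$, and take $a=e_\al$. Then $w_a$ has polynomial $(\xi,e_\al)(\xi,h'')$, where $h''=\al(h')h-\al(h)h'$ is non-zero and $\al(h'')=0$. The polynomial $\Omega w_a=-(e_\al,\Xi^2h'')$ vanishes on $\h\oplus\C e_{-\al}$, while $w_a$ does not. Since $\cP(0)\neq0$, the tensor $w_a$ is not an eigenvector of $\Omega$. As $\Omega$ is semisimple, $w_a$ has non-zero components for two distinct roots of $\cP$.

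By Lemmas \ref{two} and \ref{three}, the hypothesis gives $(\Omega-2k)Q_\nu(\Omega)w_a=0$. The monic cubics $(X-2k)Q_\nu(X)$ and $\cP(X)$ therefore have two distinct roots in common. They also have the same coefficient $\hv$ of $X^2$. So they are equal, and $\cP(2k)=0$.
\end{proof}

\section{Evaluation Representations of the Affine Yangian}\label{sec:yangian}

\subsection{Relations of degree one}

For $y\in\gh$ define an operator on smooth modules by
\begin{equation}\label{gamma}
\Gamma(y)=\frac12\sum_{\gamma>0}[e_{-\gamma},y]\,e_\gamma .
\end{equation}
The sum runs over the positive roots of $\gh$, and over dual bases of the root spaces when $\gamma$ is imaginary. We have $\Gamma(K)=0$. For $h\in\h$ we have $\Gamma(h)=\frac12\sum\gamma(h)e_{-\gamma}e_\gamma$, where only real roots contribute. The following lemma is essentially contained in \cite[Sec.3]{GNW}.

\begin{lem}\label{linear}
Let $M$ be a smooth $\gh$-module, and let two families of operators on $M$ be related by
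\begin{equation}\label{formula}
\begin{gathered}
\tilde h_{i,1}=J(h_i)-\Gamma(h_i),\qquad x^+_{i,1}=J(x_i^+)-\Gamma(x_i^+),\\
x^-_{i,1}=J(x_i^-)-\Gamma(x_i^-)+\tfrac12x_i^-h_i .
\end{gathered}
\end{equation}
Then \eqref{degone} is equivalent to
\begin{equation}\label{classical}
\begin{gathered}
{}[h_i,J(h_j)]=0,\qquad[J(h_i),x_j^\pm]=[h_i,J(x_j^\pm)]=\pm b_{ij}J(x_j^\pm),\\
[J(x_i^+),x_j^-]=[x_i^+,J(x_j^-)]=\delta_{ij}J(h_i),\qquad
[J(x_i^\pm),x_j^\pm]=[x_i^\pm,J(x_j^\pm)].
\end{gathered}
\end{equation}
\end{lem}
\begin{proof}
The relations \eqref{classical} are the homogeneous part of the inhomogeneous linear relations \eqref{degone}. So it is enough to verify \eqref{degone} for $J=0$.

The adjoint actions of $h_j$, $x_j^+$ and $x_j^-$ send the tensor $\sum_{\gamma>0}e_{-\gamma}\otimes e_\gamma$ to $0$, $h_j\otimes x_j^+$ and $-x_j^-\otimes h_j$ respectively. This follows from \cite[Lemma 2.4]{Kac}. Hence $[h_j,\Gamma(y)]=\Gamma([h_j,y])$ and
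\[
[x_j^+,\Gamma(y)]=\Gamma([x_j^+,y])-\tfrac12[y,h_j]x_j^+,\qquad
[x_j^-,\Gamma(y)]=\Gamma([x_j^-,y])+\tfrac12[y,x_j^-]h_j .
\]
Put $w_i^+=\Gamma(x_i^+)$ and $w_i^-=\Gamma(x_i^-)-\frac12x_i^-h_i$. Taking for $y$ a Chevalley generator, we obtain
\begin{gather*}
[\Gamma(h_i),x_j^\pm]=\pm b_{ij}w_j^\pm,\qquad
[w_i^+,x_j^-]=[x_i^+,w_j^-]=\delta_{ij}\bigl(\Gamma(h_i)-\tfrac12h_i^2\bigr),\\
[w_i^\pm,x_j^\pm]+[w_j^\pm,x_i^\pm]=\mp\tfrac12b_{ij}\{x_i^\pm,x_j^\pm\}.
\end{gather*}
These are the required relations.
\end{proof}

The operators $\Gamma(h)$ are not modes of local fields. Their commutators are.

\begin{prop}\label{cubic}
On any smooth module of level $k$ one has
\[
[\Gamma(h),\Gamma(h')]=-\tfrac1{12}\,o\bigl(S(h,h')\bigr)\qquad(h,h'\in\h).
\]
\end{prop}

The proof is given in Appendix \ref{app:cubic}.

\subsection{The evaluation formula}

Let $k$ be a Vogel level. Let $\F=\C[B_{-1},B_{-2},\dots]$ be the Fock space of the Heisenberg algebra
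\[
[B_m,B_n]=\nu_k\,m\,\delta_{m+n,0},\qquad B_0=0 .
\]
It is irreducible because $\nu_k\neq0$. We give $B_n$ the weight $n\delta$.

\begin{thm}\label{evaluation}
Let $k$ be a Vogel level and $M$ an $L_k(\g)$-module. Define operators on $M\otimes\F$ by
\begin{equation}\label{J}
J(x(m))=\sum_{n\in\Z}x(m+n)B_{-n},\qquad J(K)=0 .
\end{equation}
Then \eqref{formula} extends the action of $\gh$ to an action of $Y(\gh)$ on $M\otimes\F$. If $M=L(\la)$, this representation is irreducible and isomorphic to $\LL_Y(\la)$.
\end{thm}
\begin{proof}
From \eqref{J} we get
\begin{equation}\label{Jbracket}
[J(x(m)),y(n)]=J([x,y](m+n))-kn\,(x,y)B_{m+n}.
\end{equation}
For two Chevalley generators $x(m),y(n)$ one has $(x,y)=0$ or $m+n=0$, because $\theta$ is not a simple root. So \eqref{classical} holds, and \eqref{degone} follows by Lemma \ref{linear}.

We turn to \eqref{degtwo}. Since $J(K)=\Gamma(K)=0$, it suffices to show that the operators $J(h)-\Gamma(h)$, $h\in\h$, commute. By \eqref{Jbracket},
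\[
[J(h),\Gamma(h')]=\frac12\sum_{\gamma>0}\gamma(h)\gamma(h')\bigl(e_{-\gamma}J(e_\gamma)-J(e_{-\gamma})e_\gamma\bigr).
\]
This is symmetric in $h$ and $h'$. Hence the mixed terms cancel, and Proposition \ref{cubic} gives
\begin{equation}\label{defect}
[J(h)-\Gamma(h),J(h')-\Gamma(h')]=[J(h),J(h')]-\tfrac1{12}\,o\bigl(S(h,h')\bigr).
\end{equation}
In $[J(h),J(h')]$ the terms quadratic in $B$ cancel, and what remains is
\[
[J(h),J(h')]=\nu_k\sum_{n>0}n\bigl(h(-n)h'(n)-h'(-n)h(n)\bigr)=\frac{\nu_k}2\,o\bigl(D(h,h')\bigr).
\]
So \eqref{defect} equals $-\frac1{12}o(N_{\nu_k}(h,h'))$. This vanishes by Proposition \ref{nullprop}(i). Theorem \ref{minimal} now gives the action.

Let $M=L(\la)$. A $Y(\gh)$-submodule is stable under $\gh$ and hence under $\Gamma(h)$, so it is stable under $J(h)$. By \eqref{Jbracket} it is then stable under all $J(e_\al(m))$. It is therefore also stable under
\[
[J(e_\al(n)),e_{-\al}(0)]-[J(e_\al(0)),e_{-\al}(n)]=knB_n .
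\]
This proves irreducibility.

Let $v$ be the highest weight vector. It is killed by $\Gamma(x_i^-)$ and $J(x_i^-)$, so $x^-_{i,1}v=\frac12\la_ix_i^-v$. The weight spaces of weights $\la$ and $\la-\al_i$ have dimension at most one, so $\tilde h_{i,1}$ acts on them by scalars. The relation $[\tilde h_{i,1},x^-_{i,n}]=-b_{ii}x^-_{i,n+1}$ then gives $x^-_{i,n}v=(\la_i/2)^nx_i^-v$. Applying $x_i^+$, we obtain $h_{i,n}v=\la_i(\la_i/2)^nv$, which is the highest weight of $\LL_Y(\la)$.
\end{proof}

\noindent{\it Remark.} The generators with $i\neq0$ preserve the degree. So each homogeneous component of $L_k(\g)\otimes\F$ is a finite dimensional module of the Yangian of $\g$. In degree one we recover Drinfeld's module $\g\oplus\C$ \cite{Drinfeld}. Its structure constant is $k\nu_k=-k_1k_2k_3/2$, which is the same for the three levels, as it must be.

\subsection{Classification of the levels}

We call a $Y(\gh)$-module graded if it is graded by the affine weights, with $x^\pm_{i,n}$ of weight $\pm\al_i$ and $h_{i,n}$ of weight $0$.

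\begin{thm}\label{converse}
Let $k\neq0$. Let $F=\bigoplus_{n\geq0}F_n$ be a vector space with $\dim F_0=1$, where $F_n$ has weight $-n\delta$. Suppose that the $\gh$-module $M=L_k(\g)\otimes F$ extends to a graded $Y(\gh)$-module. Then $k$ is a Vogel level.
\end{thm}
\begin{proof}
We first show that the action must have the shape \eqref{J}. Define $J(h_i)$ and $J(x_i^\pm)$ by \eqref{formula}. They satisfy \eqref{classical}.

Let $\mathfrak t$ be the universal central extension of $\g\otimes R$, where $R=\C[t^{\pm1},s^{\pm1}]$. Its center is $\Omega^1_R/dR$, and
\[
[x\otimes f,y\otimes g]=[x,y]\otimes fg+(x,y)\,\overline{g\,df}.
\]
By \cite[Sec.3]{MRY}, $\mathfrak t$ is presented by the elements $x_i^\pm\otimes s^n$, $h_i\otimes s^n$ and one central element, subject to the loop form of the Chevalley--Serre relations. Consider the semidirect sum $\gh\ltimes\End M$, in which $\End M$ is an abelian ideal. We claim that
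\[
y\otimes s^n\ \longmapsto\ (y,\,nJ(y))\qquad(y=x_i^\pm,\ h_i),
\]
with the central generator sent to $0$, defines a homomorphism $\mathfrak t\to\gh\ltimes\End M$. The quadratic relations are \eqref{classical}. The Serre relations follow by applying $\ad J(h)$ to those of $\gh$. Indeed, $\al_i$ and $\al_j$ $(i\neq j)$ take arbitrary values on the span of $h_0,\dots,h_r$.

Let $J(x(m))$ and $kB_n$ be the second components of the images of $x\otimes t^ms$ and of $\overline{t^{n-1}s\,dt}$. Then \eqref{Jbracket} holds and $B_n$ commutes with $\gh$. So $B_n$ is an endomorphism of $F$ of weight $n\delta$. The differences
\[
J'(x(m))=J(x(m))-\sum_nx(m+n)B_{-n}
\]
satisfy $[J'(x(m)),y(n)]=J'([x,y](m+n))$. Their matrix elements from $\one\otimes F$ to $\one\otimes F$ vanish, because $\g=[\g,\g]$ acts trivially on the vacuum. The module $L_k(\g)$ and its graded dual are generated by their vacuum vectors. By induction on the degrees, all matrix elements of $J'$ vanish. Hence $J(h)=\sum_nh(n)B_{-n}$ for $h\in\h$.

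The derivation of \eqref{defect} used only \eqref{Jbracket}. So \eqref{degtwo} gives $[J(h),J(h')]=\frac1{12}o(S(h,h'))$. Let $\mu_n$ be the scalar by which $B_nB_{-n}$ acts on $F_0$. Taking the component from $F_0$ to $F_0$, we obtain on $L_k(\g)$
\begin{equation}\label{compressed}
\sum_{n>0}\mu_n\bigl(h(-n)h'(n)-h'(-n)h(n)\bigr)=\tfrac1{12}\,o\bigl(S(h,h')\bigr).
\end{equation}
Apply both sides to $a(-2)\one$ with $a=e_\al$, and work modulo $\g(-2)\one$. On the left only $n=1$ contributes, and it gives $\mu_1\st{w_a}\equiv\mu_1a(1)D(h,h')$. On the right we use the commutator formula
\[
[a(-2),S_{(2)}]=\sum_{j\geq0}\binom{-2}j\,(a(j)S)_{(-j)}
\]
for the modes of $S=S(h,h')$, where $o(S)=S_{(2)}$. On the vacuum the terms $j=0$ and $j\geq3$ vanish, and the term $j=2$ lies in $\g(-2)\one$. Hence $o(S)a(-2)\one\equiv2a(1)S$.

Thus \eqref{compressed} says that $e_\al(1)N_{\mu_1}(h,h')\in\cI_k+\g(-2)\one$. The result follows from Proposition \ref{nullprop}(ii).
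\end{proof}

\section{Level-$(0,k)$ Representations}\label{sec:zerok}

\subsection{Characters}

\begin{prop}\label{compare}
Let $\la$ be any weight and let $q$ be generic for $\la$. Then $\LL_Y(\la)$ and $\LL_q(\la)$ have finite dimensional weight spaces, and $\ch\LL_q(\la)=\ch\LL_Y(\la)$.
\end{prop}

For integrable modules this is part of the equivalence in \cite{GTL}. The general case is proved in Appendix \ref{app:char}.

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) follows from Theorem \ref{evaluation} and Proposition \ref{compare}.

For (ii), Proposition \ref{compare} shows that the $\gh$-module $\LL_Y(k\Lambda_0)$ lies in category $\mathcal O$. By the hypothesis on its character, all its composition factors are of the form $L(k\Lambda_0-n\delta)$ with $n\geq0$. Since $k\neq-\hv$, the Casimir operator of $\gh$ has different eigenvalues for different $n$. Irreducible modules have no self-extensions in category $\mathcal O$. Therefore $\LL_Y(k\Lambda_0)\cong L_k(\g)\otimes F$ with $F$ as in Theorem \ref{converse}, and that theorem applies.
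\end{proof}

Applying the dressing \eqref{dress} we obtain the elliptic version.

\begin{cor}
Under the assumptions of Theorem \ref{main}(i), the algebra $U_{q,1,p}(\gt)$ has a level-$(0,k)$ representation on $\LL_q(\la)$, extended by $p$ and by the dynamical parameters and their shifts. The space $\LL_q(\la)$ has character $\ch L(\la)/\varphi(e^{-\delta})$.
\end{cor}

\subsection{Examples}

We write graded dimensions in the variable $x=e^{-\delta}$.

For $\g=E_8$ one has $S^2\g=\mathbf 1\oplus\mathbf{3875}\oplus\mathbf{27000}$, and $\Omega$ acts on these summands by $-60$, $-12$ and $2$. Lemma \ref{two} and Theorem \ref{main} give the graded dimensions of $\LL_q(k\Lambda_0)$ as follows.
\[
\begin{array}{ll}
k=1:&1+249x+4374x^2+\cdots,\\
k=-6:&1+249x+27499x^2+\cdots,\\
k=-10:&1+249x+31374x^2+\cdots.
\end{array}
\]

For $\g=D_4,E_6,E_7,E_8$ and $k=-\hv/6-1$, the weights $\la$ to which Theorem \ref{main}(i) applies are classified in \cite{AM}. The vacuum characters are quasi-modular forms \cite{AK}. For instance, the graded dimension of $\LL_q(-2\Lambda_0)$ in type $D_4$ is
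\[
\frac1{\varphi(x)^{11}}\sum_{n\geq1}n\,\sigma_3(n)\,x^{n-1}=1+29x+359x^2+\cdots,
\qquad\sigma_3(n)=\sum_{d\mid n}d^3 .
\]

\section{Level-$(k,0)$ Representations and their $Z$-algebra Structure}\label{sec:kzero}

In this section $\g$ is simply laced and $q$ is transcendental. We need the automorphism which exchanges the two loop directions.

\begin{thm}[\cite{Miki,Laurie}]\label{miki}
After adjoining square roots of the central elements, $U_q(\gt)$ has an automorphism $\varpi$ with the following properties.
\begin{enumerate}
\item[(i)] It maps the horizontal subalgebra onto the vertical one, by the isomorphism between the Drinfeld and the Drinfeld--Jimbo presentations of $U_q(\gh)$.
\item[(ii)] It sends $q^c$ to $K_\delta$ and $K_\delta$ to $q^{-c}$.
\item[(iii)] It sends elements of loop degree $n$ to elements whose weight lies in $n\delta+\sum_{i\neq0}\Z\al_i$.
\end{enumerate}
\end{thm}

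Let $L_q(\la)$ be the irreducible $U_q(\gh)$-module of highest weight $\la$.

\begin{thm}\label{levelk}
Let $k$ be a Vogel level and let $L(\la)$ be an $L_k(\g)$-module with all $\la_i\in\Q$. Then the action of the horizontal subalgebra on the first factor of $L_q(\la)\otimes\F$ extends to an irreducible representation of $U_q(\gt)$ of level $(k,0)$.
\end{thm}
\begin{proof}
Let $M$ be the pull-back of $\LL_q(\la)$ by $\varpi$. It is irreducible of level $(k,0)$, and it is graded by the loop degree with degrees bounded above. By Theorem \ref{main}, its character as a module of the horizontal subalgebra is $\ch L(\la)/\varphi(e^{-\delta})$.

For $m\neq0$, the matrix $([b_{ij}m])_{i,j\in I}$ and its submatrix indexed by $I\setminus\{0\}$ are invertible, because $q$ is transcendental. Define $c_i(m)$ by $\sum_ic_i(m)[b_{ij}m]=\delta_{j,0}$. Then $c_0(m)\neq0$, since it is the ratio of the two determinants. The elements $\beta_m=\sum_ic_i(m)H_{i,m}$ commute with the horizontal subalgebra, and on $M$ they satisfy
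\[
[\beta_m,\beta_n]=\delta_{m+n,0}\,\frac{[km]}m\,c_0(-m).
\]
This is a non-degenerate Heisenberg algebra. Hence $M\cong M'\otimes\F$, where $M'$ is the joint kernel of the $\beta_m$ with $m>0$, and $\ch M'=\ch L(\la)$.

The $U_q(\gh)$-module $M'$ contains a highest weight vector of weight $\la$. So $L_q(\la)$ is a subquotient of $M'$. The entries of the Shapovalov form for $\la$ are rational functions of a root of $q$, with rational coefficients. They specialize at $1$ to the entries of the classical form. As $q$ is transcendental, it follows that $\ch L_q(\la)\geq\ch L(\la)$ coefficientwise. Therefore $M'=L_q(\la)$.
\end{proof}

Recall from \cite[Sec.5]{KO} that the $Z$-algebra is generated by the currents $X_i^\pm(z)$ stripped of their Heisenberg factors. It acts on the \emph{vacuum space}, the joint kernel of the $H_{i,m}$ with $m>0$. The same definitions with $i\neq0$ give the $Z$-algebra and the vacuum space for $U_q(\gh)$.

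\begin{cor}
Let $k$ and $\la$ be as in Theorem \ref{levelk}.
\begin{enumerate}
\item[(i)] The action of the $Z$-algebra of $U_q(\gh)$ on the vacuum space of $L_q(\la)$ extends, on the same space, to the $Z$-algebra of $U_q(\gt)$.
\item[(ii)] Let $p\in\C$ be such that neither $p$ nor $p^*=pq^{-2k}$ is a root of unity. Then \eqref{dress} defines a level-$(k,0)$ action of the elliptic currents of $U_{q,1,p}(\gt)$ on $L_q(\la)\otimes\F$, extended by the dynamical shifts.
\end{enumerate}
\end{cor}
\begin{proof}
(i) Since $c_0(m)\neq0$, the element $H_{0,m}$ is a linear combination of $\beta_m$ and the $H_{i,m}$ with $i\neq0$. So the vacuum space of $L_q(\la)\otimes\F$ is that of $L_q(\la)$. The $Z$-operators with $i\neq0$ involve only the horizontal subalgebra.

(ii) The degrees are bounded above. In \eqref{dress} the creation operators stand on the left and the annihilation operators on the right. So every mode acts on a given vector by a finite sum.
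\end{proof}

\noindent{\it Remark.} To restore the grading by the full affine root lattice, one tensors with $\C[e^{\pm\delta}]$ and multiplies $X_0^\pm(z)$ by $e^{\pm\delta}$. For $k=1$ the vacuum space then becomes the group algebra of the affine root lattice, as in \cite{KO}. For the negative Vogel levels, the role of that group algebra is played by the vacuum space of a non-integrable module.

\medskip
\noindent{\it Remark.} For simply laced $\g$, the numbers $-2k_2$ and $-2k_3$ are the degrees of two of the three generating invariants of the finite group $G\subset SL_2(\C)$ attached to $\g$ by the McKay correspondence. Level one is related to the Hilbert schemes of points on $\C^2/G$ \cite{Nakajima}. This suggests that the negative levels are related to the divisors in $\C\times\C^2/G$ defined by these invariants. We have not established such an interpretation.

\appendix

\section{Proof of Proposition \ref{cubic}}\label{app:cubic}

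Set $\omega(\al,\beta)=\al(h)\beta(h')-\beta(h)\al(h')$. For real roots of $\gh$ with $\al+\beta+\gamma=0$ put
\[
c(\al,\beta,\gamma)=\omega(\al,\beta)\,([e_{-\al},e_{-\beta}],e_{-\gamma}).
\]
Both factors are totally antisymmetric, so $c$ is totally symmetric. It depends only on the finite parts of the roots. It vanishes unless these are pairwise non-proportional.

For a set $\Pi$ of real roots define
\[
T(\Pi)=\sum_{j=0}^3\binom3jT_j(\Pi),\qquad T_j(\Pi)=\sum c(\al,\beta,\gamma)\,e_\al e_\beta e_\gamma .
\]
The sum in $T_j(\Pi)$ runs over the ordered triples with sum zero whose first $j$ entries lie outside $\Pi$ and whose other entries lie in $\Pi$. We use the set $\Pi_+$ of positive real roots and the set $\Pi_0=\{\al+n\delta\mid n\geq0\}$. All sums below are finite on a given vector.

\medskip\noindent$\bullet$ \emph{The commutator equals $-\frac1{24}T(\Pi_+)$.}
We have
\[
[\Gamma(h),\Gamma(h')]=\frac18\sum_{\al,\beta\in\Pi_+}\omega(\al,\beta)\,[e_{-\al}e_\al,\,e_{-\beta}e_\beta],
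\]
and the commutator in the sum is
\[
e_{-\al}e_{-\beta}[e_\al,e_\beta]+[e_{-\al},e_{-\beta}]e_\beta e_\al
+e_{-\al}[e_\al,e_{-\beta}]e_\beta+e_{-\beta}[e_{-\al},e_\beta]e_\al .
\]
When $\omega(\al,\beta)\neq0$, each bracket here is zero or a real root vector. After summation with the weight $\omega(\al,\beta)$, the first two terms give $T_2(\Pi_+)$ and $T_1(\Pi_+)$. The last two are exchanged by $\al\leftrightarrow\beta$. Each of them gives $-T_1(\Pi_+)-T_2(\Pi_+)$, since
\[
\omega(\al,\beta)[e_\al,e_{-\beta}]=-c(-\al,\beta,\al-\beta)\,e_{\al-\beta}.
\]
The total is $-\frac18(T_1+T_2)(\Pi_+)$. This equals $-\frac1{24}T(\Pi_+)$, because $T_0(\Pi_+)=T_3(\Pi_+)=0$.

\medskip\noindent$\bullet$ \emph{The zero mode of $S(h,h')$ equals $\frac12T(\Pi_0)$.}
The polynomial of $s_{h,h'}$ is $(\xi,[[\xi,h],[\xi,h']])$. Substituting $[\xi,h]=\sum_\al\al(h)(\xi,e_\al)e_{-\al}$, we find
\[
s_{h,h'}=\frac12\sum c(\al,\beta,\gamma)\,e_\al\otimes e_\beta\otimes e_\gamma ,
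\]
where the sum is over roots of $\g$. In every term of a nested normally ordered product of three currents, the negative modes stand to the left of the non-negative ones. The claim follows from the symmetry of $c$.

\medskip\noindent$\bullet$ \emph{$T(\Pi_0)=T(\Pi_+)$.}
The two sums differ only through the triples which contain a root of $\g$. There are two kinds of them.

Consider first the unordered triples $\{\al,\beta+n\delta,\gamma-n\delta\}$, where $n>0$ and $\al,\beta,\gamma$ are roots of $\g$. For $\al>0$ the two contributions agree. For $\al<0$ their difference is
\[
3c\,\bigl(e_\gamma(-n)\{e_\al,e_\beta(n)\}-\{e_\gamma(-n),e_\al\}e_\beta(n)\bigr)
=-3c\,[e_\al,\,e_\gamma(-n)e_\beta(n)],
\]
where $c=c(\al,\beta,\gamma)$. Put $h^\al=\al(h)h'-\al(h')h$. Then $\beta(h^\al)=\omega(\al,\beta)$ and $[e_\al,h^\al]=0$. For fixed $\al$ and $n$ we have
\[
\sum_\beta c\,e_\gamma(-n)e_\beta(n)=\sum_\mu[e_{-\al},I_\mu](-n)\,[h^\al,I_\mu](n).
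\]
By equivariance, the bracket of $e_\al$ with this operator is
\[
\sum_\mu[h_\al,I_\mu](-n)\,[h^\al,I_\mu](n)=-\sum_\beta(\al,\beta)\,\omega(\al,\beta)\,e_{-\beta}(-n)e_\beta(n).
\]
The sum of this over $\al<0$ is zero, because $\sum_{\al<0}(\al,\beta)\al=\hv\beta$ and $\omega(\beta,\beta)=0$.

Consider next the triples of roots of $\g$. Their contributions to $T(\Pi_0)$ and $T(\Pi_+)$ lie in $U(\g)$. Both are odd under $\tau$, since $c(-\al,-\beta,-\gamma)=-c(\al,\beta,\gamma)$. They differ by reorderings of factors. So their difference is a linear combination of elements $e_{-\gamma}e_\gamma$, which are fixed by $\tau$. Hence the difference is zero.

The three claims prove the proposition. \qed

\section{Proof of Proposition \ref{compare}}\label{app:char}

Fix $\beta\in\sum_i\Z_{\geq0}\al_i$, of height $n$. Let $v$ be the highest weight vector and $v^*$ the dual covector. In either module, the dimension of the weight space of weight $\la-\beta$ is the rank of the pairing $\langle v^*,efv\rangle$. Here $e$ and $f$ run over the products of raising and lowering generators of weights $\beta$ and $-\beta$. We write both pairings as the same contour integral, up to invertible factors.

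Let $\mathcal L$ be the $\Q$-span of $1,\la_0,\dots,\la_r$. Choose finite unions $D_1,\dots,D_n$ of disjoint small closed discs centered in $\mathcal L$, such that
\begin{itemize}
\item the interior of $D_1$ contains all $\la_i/2$;
\item the interior of $D_{m+1}$ contains $D_m$ and all $D_m\pm b_{ij}/2$.
\end{itemize}
The radii can be made arbitrarily small in fixed proportion. Since $q$ is generic for $\la$, we may assume that $u\mapsto q^{2u}$ is injective on $D_n$.

\medskip\noindent$\bullet$ \emph{The Yangian.}
Define $x_i^\pm[\phi]$ for polynomials $\phi$ by linearity and $x_i^\pm[u^m]=x^\pm_{i,m}$. Set
\[
G_{ij}(u)=\frac{u+b_{ij}/2}{u-b_{ij}/2},\qquad\Psi_i(u)=\frac{u+\la_i/2}{u-\la_i/2}.
\]
The defining relations give
\[
h_i(u)\,x_j^-[\chi]=x_j^-[\chi(\cdot)G_{ij}(\cdot-u)]\,h_i(u)
\]
as series in $u^{-1}$. They also show that $[x_i^+[\phi],x_j^-[\chi]]$ is $\delta_{ij}$ times the coefficient of $u^{-1}$ in $\phi(u)\chi(u)h_i(u)$. For a rational function, that coefficient is the sum of the residues in $\C$. Moving the raising generators to the right, we obtain
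\begin{multline}\label{pairing}
\bigl\langle v^*,\,x^+_{j_1}[\phi_1]\cdots x^+_{j_n}[\phi_n]\;x^-_{i_n}[\chi_n]\cdots x^-_{i_1}[\chi_1]\,v\bigr\rangle\\
=\sum_\sigma\oint_{\partial D_1}\frac{du_1}{2\pi\sqrt{-1}}\cdots\oint_{\partial D_n}\frac{du_n}{2\pi\sqrt{-1}}
\prod_m\phi_{\sigma(m)}(u_m)\chi_m(u_m)\Psi_{i_m}(u_m)
\prod_{\substack{l<m\\ \sigma(l)<\sigma(m)}}G_{i_li_m}(u_l-u_m).
\end{multline}
The sum is over the permutations with $j_{\sigma(m)}=i_m$. The term $\sigma$ is the one in which the raising generator number $\sigma(m)$ removes the lowering generator number $m$.

The right hand side makes sense when $\prod\phi_m$ and $\prod\chi_m$ are replaced by arbitrary holomorphic functions $\phi$ and $\chi$ on $D_n^{\,n}$. Shrinking the radii shows that it depends only on jets of bounded order of $\phi$ and $\chi$ at the finitely many centers. So it is a pairing between two finite dimensional spaces of jets, each a direct sum over words. Polynomials realize all such jets. Hence the rank of this pairing is the dimension of the weight space of $\LL_Y(\la)$.

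\medskip\noindent$\bullet$ \emph{The toroidal algebra.}
Use Laurent polynomials in $z$ as test functions, and put $g_{ij}(z)=(q^{b_{ij}}z-1)/(z-q^{b_{ij}})$. For $q^{c/2}=1$ we have
\[
\Phi_i^\pm(z)\,X_j^-[\chi]=X_j^-[\chi(\cdot)g_{ij}(\cdot/z)]\,\Phi_i^\pm(z)
\]
as series in $z^{\mp1}$. The commutator $[X_i^+[\phi],X_j^-[\chi]]$ is $\delta_{ij}/(q_i-q_i^{-1})$ times the constant term of $\phi\chi(\Phi_i^+-\Phi_i^-)$. For the two expansions of a rational function, this constant term is the sum of the residues in $\C^\times$ with respect to $dz/z$.

Now substitute $z=q^{2u}$. Up to a non-zero constant depending only on $\beta$, we obtain \eqref{pairing} with two changes. First, $\Psi_i$ is multiplied by a function which is holomorphic and invertible at every point of $\mathcal L$. Second, $G_{ij}(u)$ is multiplied by $U_{ij}(u)/U_{ij}(-u)$, where
\[
U_{ij}(u)=\frac{\sinh\hbar(u+b_{ij}/2)}{u+b_{ij}/2}.
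\]
By genericity, $U_{ij}$ is also holomorphic and invertible on $\mathcal L$. We have
\[
\prod_{\substack{l<m\\ \sigma(l)<\sigma(m)}}\frac{U_{i_li_m}(u_l-u_m)}{U_{i_li_m}(u_m-u_l)}
=\frac{\prod_{\sigma(l)<\sigma(m)}U_{i_li_m}(u_l-u_m)}{\prod_{l<m}U_{i_li_m}(u_m-u_l)}.
\]
The numerator is a fixed function of the arguments of $\phi$, depending only on the word $(j_1,\dots,j_n)$. The denominator is a fixed function of the arguments of $\chi$, depending only on $(i_1,\dots,i_n)$.

Thus the toroidal pairing is obtained from \eqref{pairing} by multiplying $\phi$ and $\chi$ by invertible functions. Laurent polynomials in $q^{2u}$ realize all jets at the centers, because $u\mapsto q^{2u}$ is injective there. So the two pairings have the same finite rank. \qed

\end{document}
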